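\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={\rm(\arabic*)}, ref={\rm\arabic*}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
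\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oeta}{\overline{\eta}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\step}[2]{\medskip\noindent\fbox{Step #1:} \emph{#2}}

\title[Pseudo-effectivity of the relative log canonical divisor]{Pseudo-effectivity of the relative log canonical divisor and separability in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E99, 14G17, 14D06, 13A18}
\keywords{Semi-positivity, relative canonical divisor, log canonical pairs, Cartier operator, inseparable fibrations}

\begin{document}

\begin{abstract}
Let $f\colon X\to T$ be a surjective morphism from a normal projective variety to a smooth projective variety in characteristic $p>0$, and let $\Delta$ be an effective $\bQ$-divisor on $X$. We show that $K_{X/T}+\Delta$ is pseudo-effective if the geometric generic fiber is log canonical with pseudo-effective log canonical divisor. This follows from a birational criterion that also contains Patakfalvi's theorem on non-uniruled fibers. The dimension and the characteristic are arbitrary, and resolution of singularities is not assumed. In its place we prove that the log discrepancy of a real valuation, defined by logarithmic forms, is controlled by nearby divisorial valuations.

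We also answer negatively Patakfalvi's question whether the geometric generic fiber may be non-reduced: if $f$ is inseparable and $\dim T\geq 2$, then pseudo-effectivity always fails after blowing up points of $T$. This gives a necessary and sufficient condition for the relative canonical divisor to be pseudo-effective on all models of a fibration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\emph{We work over an algebraically closed field $k$ of characteristic $p>0$, except where another field is named.}

Let $f\colon X\to T$ be a fibration of smooth projective varieties with geometric generic fiber $X_{\oeta}$. In characteristic zero, each of the following equivalent hypotheses makes $K_{X/T}$ pseudo-effective:
\begin{enumerate}[leftmargin=60pt]
\item[(Psef)] the canonical divisor of $X_{\oeta}$ is pseudo-effective;
\item[(N-ur)] the variety $X_{\oeta}$ is not uniruled.
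\end{enumerate}
This goes back to Viehweg and is proved in \cite[Theorem V.4.1]{Nak04}. For the underlying positivity theorems for log canonical pairs, see \cite{Cam04,Fuj17}. In characteristic $p$ the two hypotheses differ, and the closest earlier results are the following.
\begin{itemize}
\item Condition (Psef) alone is not sufficient \cite{CEKZ21}. In the counterexamples the geometric generic fiber is a singular rational curve.
\item Frobenius methods give positivity under further hypotheses on the fiber. One asks either that it is $F$-pure with \emph{nef} log canonical divisor \cite{Pat14,Eji22}, or that its canonical ring is finitely generated and has enough Frobenius stable sections \cite{Eji17}.
\item Patakfalvi proved that (N-ur) is sufficient if $X_{\oeta}$ is integral and $f$ is a local complete intersection morphism \cite{Pat25}. He asked whether the integrality can be removed.
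\end{itemize}
These results do not settle (Psef) even for smooth fibers. Such a fiber can be uniruled \cite{SK79}, and it is not known to have a minimal model. Our main theorem proves the statement for all log canonical fibers.

By a \emph{model} of a normal projective variety $Z$ we mean a normal projective variety $Z'$ with a birational morphism to $Z$.

\begin{definition}\label{def:bpsef}
Let $B$ be an effective $\bQ$-divisor on a normal projective variety $Z$ over a field. For a model $Z'$ of $Z$, take the strict transform of $B$, lower to $1$ all coefficients that exceed $1$, and add the reduced exceptional divisor. Call the result $B^{\log}_{Z'}$. The pair $(Z,B)$ is \emph{birationally pseudo-effective} if $K_{Z'}+B^{\log}_{Z'}$ is pseudo-effective for every model $Z'$.
\end{definition}

No divisor here or below is assumed to be $\bQ$-Cartier unless we say so; see Section~\ref{sec:psef}. Recall that $f$ is \emph{separable} if $X_{\oeta}$ is reduced.

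\begin{theorem}\label{thm:main}
Let $f\colon X\to T$ be a separable surjective morphism from a normal projective variety to a smooth projective variety, and let $\Delta$ be an effective $\bQ$-divisor on $X$. Let $F$ be the normalization of an irreducible component of $X_{\oeta}$, and let $\Delta_F$ be the sum of the conductor and the pullback of $\Delta$. Then $K_{X/T}+\Delta$ is pseudo-effective in each of the following cases:
\begin{enumerate}
\item\label{it:lc} $(F,\Delta_F)$ is log canonical and $K_F+\Delta_F$ is pseudo-effective;
\item\label{it:nur} $F$ is not uniruled;
\item\label{it:bir} more generally, $(F,\Delta_F)$ is birationally pseudo-effective.
\end{enumerate}
\end{theorem}

Case (\ref{it:lc}) shows that (Psef) can be insufficient only because of singularities of $X_{\oeta}$ that are worse than log canonical. It requires no nefness, no condition on $F$-singularities, no condition on the Cartier index, and no log resolution. Case (\ref{it:nur}) is the theorem of \cite{Pat25} without the complete intersection hypothesis; the non-normal total spaces allowed there are covered by normalizing.

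Theorem~\ref{thm:main} does not require connected fibers, so what remains of Patakfalvi's question is whether $X_{\oeta}$ may be non-reduced. The answer is no, whatever the fiber is.

\begin{theorem}\label{thm:insep}
Let $f\colon X\to T$ be an inseparable surjective morphism from a normal projective variety to a smooth projective variety of dimension at least $2$. Then there is a sequence of point blow-ups $T'\to T$ with the following property: $X\times_TT'$ is integral, and $K_{X'/T'}$ is not pseudo-effective for any model $X'$ of its normalization.
\end{theorem}

In particular, for every $p$ there is a fibration of a smooth projective threefold over a smooth rational surface such that the reduced geometric generic fiber is a smooth curve of genus at least $2$ and the relative canonical divisor is not pseudo-effective (Example~\ref{ex:threefold}). Together, the two theorems give an exact criterion.

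\begin{corollary}\label{cor:iff}
Let $f\colon X\to T$ be a morphism from a normal projective variety to a smooth projective variety with $f_*\sO_X=\sO_T$. The following are equivalent.
\begin{enumerate}
\item\label{it:all} $K_{X'/T'}$ is pseudo-effective whenever $T'\to T$ is a smooth projective alteration and $X'$ is a normal projective variety over $T'$ that is birational over $T'$ to the reduced main component of $X\times_TT'$.
\item\label{it:fiber} The morphism $f$ is separable, and every model of the normalization of $X_{\oeta}$ has pseudo-effective canonical divisor.
\end{enumerate}
\end{corollary}

The blow-ups in Theorem~\ref{thm:insep} cannot be omitted. Over abelian varieties and projective spaces, for instance, the answer to the question is positive.

\begin{theorem}\label{thm:neftangent}
Let $f\colon X\to T$ be a surjective morphism from a normal projective variety to a smooth projective variety with nef tangent bundle. Let $F$ be the normalization of an irreducible component of $(X_{\oeta})_{\mathrm{red}}$. If $F$ is not uniruled, or more generally if $(F,0)$ is birationally pseudo-effective, then $K_{X/T}$ is pseudo-effective.
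\end{theorem}

\subsection{The structure of the article and the outline of the proof}

The proof in \cite{Pat25} uses bend-and-break on the total space, which gives no contradiction when the fibers are uniruled. We construct sections instead. In Section~\ref{sec:proof} we show that $K_X+\Delta+(\dim T+1)f^*H$ is pseudo-effective for $H$ very ample on $T$. Frobenius base-change, used as in \cite{Pat14,Eji22,Pat25}, then removes the contribution of the base. The sections come from the minimal twist argument of Popa and Schnell \cite{PS14}, in the Frobenius form due to Ejiri \cite{Eji22}. We apply it not to the complete linear systems on the generic fiber, but to those of a small ample divisor on a model of it.

That argument needs a surjectivity property of the Frobenius trace, which can fail on log canonical varieties. The main work, done in Section~\ref{sec:forms}, is to recover it on a model. The forms $\dlog g_1\wedge\dots\wedge\dlog g_N$ are fixed by the Cartier operator. We prove that, up to an arbitrarily small error, finitely many of them account for the log discrepancies of all divisors at once (Proposition~\ref{prop:cover}). By compactness this is a statement about a single valuation, and we prove it by Taylor expansion in an almost orthogonal $p$-basis (Proposition~\ref{prop:approx}). The invariant of valuations that we use is essentially Temkin's K\"ahler seminorm \cite{Tem16}, and it is close to Canton's log discrepancy \cite{Can17}. In characteristic zero the corresponding approximation comes from log resolutions; see \cite{JM12}.

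Section~\ref{sec:insep} treats inseparable morphisms.

\section{Notation}

A \emph{variety} is an integral quasi-projective scheme over a field. From now on $f\colon X\to T$ is a surjective morphism of projective varieties over $k$, with $X$ normal and $T$ smooth. We put
\[
N=\dim X,\qquad d=\dim T,\qquad L=k(X),\qquad L_0=k(T),\qquad Z=X_\eta .
\]
Thus the generic fiber $Z$ is a normal projective variety over $L_0$. The letter $q$ always denotes a power $p^e$. We write $T^e$ for the normalization of $T$ in $L_0^{1/q}$ and $X^e$ for the normalization of $X$ in $L\cdot L_0^{1/q}$, and we write $f^e\colon X^e\to T^e$ for the induced morphism. As a scheme $T^e$ is a copy of $T$, and $T^e\to T$ is the iterated Frobenius.

For a $\bQ$-divisor $D$ on a normal variety $Y$, we regard $H^0(Y,D)$ as the space of rational functions $u$ with $u=0$ or $\divi u+D\geq0$. The product of two spaces of rational functions is the additive span of the products of their elements.

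\subsection{Pseudo-effective Weil divisors}\label{sec:psef}

A $\bQ$-divisor $D$ on a normal projective variety $Y$ is \emph{pseudo-effective} if $D+\eps A$ is $\bQ$-linearly equivalent to an effective divisor for all rational $\eps>0$, where $A$ is an ample Cartier divisor. For $\bQ$-Cartier divisors this is the usual notion. We use the following elementary facts.
\begin{itemize}
\item Pseudo-effectivity is preserved by adding effective divisors, by birational pushforward and by restriction to a generic fiber.
\item If $D+\eps_iD'$ is pseudo-effective for a sequence $\eps_i\to0$, then so is $D$.
\item A pseudo-effective divisor has non-negative degree against products of nef Cartier divisors.
\item Let $\nu\colon Y'\to Y$ be a finite surjection of normal varieties, or the normalization of a component of the base-change of $Y$ to the algebraic closure of its ground field. Then $D$ is pseudo-effective if and only if $\nu^*D$ is, as one sees by taking norms. Here $\nu^*D$ is defined over the regular locus of $Y$.
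\end{itemize}

\subsection{Frames and the Cartier operator}\label{sec:cartier}

A \emph{frame} is a tuple $g=(g_1,\dots,g_N)$ in $L^\times$ such that
\[
\dlog g:=\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_N}{g_N}\in\textstyle\bigwedge^N\Omega_{L/k}
\]
is non-zero. Equivalently, $g$ is a separating transcendence basis of $L/k$. Given a frame, every $u\in L$ has a unique expansion
\begin{equation}\label{eq:expansion}
u=\sum_{\alpha\in\{0,\dots,q-1\}^N}g^\alpha\,u_{\alpha,q}^{\,q},\qquad u_{\alpha,q}\in L .
\end{equation}
The iterated Cartier operator is given by $\sC^e(u\dlog g)=u_{0,q}\dlog g$. It does not depend on the frame, and it preserves regularity of top forms on smooth varieties \cite[Section 1.3]{BK05}.

Fix a non-zero $\xi\in\bigwedge^N\Omega_{L/k}$. If $Y$ is a model of $X$ or of $Z$, we take $K_Y:=\divi_Y\xi$. Put
\[
\phi_q(u):=\sC^e(u\xi)/\xi,\qquad h_g:=\xi/\dlog g .
\]
Then $\phi_q\colon L\to L$ is additive, and
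\begin{gather}
\phi_q(u^qu')=u\,\phi_q(u'),\qquad \phi_q(1/h_g)=1/h_g,\label{eq:fixed}\\
\phi_q\big(H^0(Y,K_Y+qP)\big)\subseteq H^0(Y,K_Y+P)\label{eq:trace}
\end{gather}
for every integral Weil divisor $P$ on $Y$. The inclusion is checked at the generic points of prime divisors.

\section{A model covered by logarithmic forms}\label{sec:forms}

For a real valuation $v$ of $L$ that is trivial on $k$, define
\[
\lambda(v):=\sup_{g\text{ a frame}}v(h_g)\in\bR\cup\{\infty\}.
\]
Let $E$ be a prime divisor over $X$. Take a frame consisting of a uniformizer of $\ord_E$ and lifts of a separating transcendence basis of $k(E)$. It shows that
\begin{equation}\label{eq:divisorial}
\lambda(t\ord_E)\geq t(\ord_E\xi+1)\qquad(t>0).
\end{equation}

\subsection{Approximation by divisorial valuations}

\begin{proposition}\label{prop:approx}
Let $v$ be a non-trivial real valuation of $L$ that is trivial on $L_0$, with $\lambda(v)<\infty$. Let $S\subset L^\times$ be finite, and let $\eps>0$. Then there are a prime divisor $E$ over $Z$ and a positive multiple $w$ of $\ord_E$ such that
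\begin{enumerate}
\item\label{it:close} every $u\in S$ satisfies $w(u)\geq v(u)-\eps$, and also $w(u)\geq0$ if $v(u)\geq0$;
\item\label{it:disc} $\lambda(w)\leq\lambda(v)+\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
After rescaling $v$ and $\eps$, there is $c\in L$ with $v(c)=1$. Fix $\delta>0$ with
\[
\big(1+N(2N+2)p\big)\delta\leq\eps .
\]

\step{1}{An almost orthogonal $p$-basis.} Choose a frame $g$ with $v(h_g)>\lambda(v)-\delta$, and put $\theta_i=g_i\,\partial/\partial g_i$. If $\theta_iu\neq0$, then replacing $g_i$ by $u$ gives a frame $g'$ with $h_{g'}=h_g\,u/\theta_iu$. Since $v(h_{g'})\leq\lambda(v)$, we get
\[
v(\theta_iu)\geq v(u)-\delta\qquad\text{for all }u\in L .
\]
We claim that the terms of \eqref{eq:expansion} satisfy
\begin{equation}\label{eq:orth}
v(g^\alpha u_{\alpha,q}^{\,q})\geq v(u)-N(q-1)\delta .
\end{equation}
For $q=p$ this holds because $\theta_i$ acts on $g^\alpha L^p$ as multiplication by $\alpha_i$, so that
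\[
g^\alpha u_{\alpha,p}^{\,p}=\prod_{i=1}^N\big(1-(\theta_i-\alpha_i)^{p-1}\big)u .
\]
For higher $q$ we use the identity
\begin{equation}\label{eq:iterate}
u_{\alpha+p\beta,\,pq}=(u_{\alpha,p})_{\beta,q}\qquad(0\leq\alpha_i<p,\ \ 0\leq\beta_i<q).
\end{equation}
By induction it gives
\[
v\big(g^{\alpha+p\beta}u_{\alpha+p\beta,pq}^{\,pq}\big)\geq v(g^\alpha u_{\alpha,p}^{\,p})-pN(q-1)\delta\geq v(u)-N(pq-1)\delta .
\]

\step{2}{A stable finite-dimensional space.} The device of this step is familiar from Christol's theorem on algebraic power series \cite{Chr79}. The finitely many maps $u\mapsto u_{\alpha,p}$ are $\sO_X$-linear on the Frobenius pushforward of $\sO_X$, which is coherent. So they send $\sO_X$ into $\sO_X(\Theta)$ for some effective Cartier divisor $\Theta$, which we are free to enlarge. They then send $\sO_X(2\Theta)\subseteq\sO_X(p\Theta)$ into $\sO_X(2\Theta)$. By \eqref{eq:iterate}, the finite-dimensional $k$-space $U:=H^0(X,2\Theta)$ is stable under all the maps $u\mapsto u_{\alpha,q}$. We take $\Theta$ so large that $U$ contains $S$, $c$, $1/h_g$, all the $g_i$, and generators of the fields $L$ and $L_0$ over $k$.

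\step{3}{A first divisorial valuation.} Choose a basis $b_j$ of $U$ adapted to the filtration by $v$, and an integer $m>1/\delta$. Let $R$ be the integral closure in $L$ of the $L_0$-algebra generated by $c$ and the elements $b_j^m/c^{\lfloor mv(b_j)\rfloor}$. It is a normal finitely generated $L_0$-algebra with fraction field $L$. As $v\geq0$ on $R$, the element $c$ is not a unit of $R$. Let $w_0$ be the valuation of a height one prime containing $c$, scaled so that $w_0(c)=1$. It is discrete and trivial on $L_0$, and its residue field has transcendence degree $N-1$ over $k$. Every $0\neq u\in U$ is a $k$-linear combination of those $b_j$ with $v(b_j)\geq v(u)$. Hence
\begin{equation}\label{eq:w0}
w_0(u)\geq\lfloor mv(u)\rfloor/m\geq v(u)-\delta\qquad(0\neq u\in U).
\end{equation}

\step{4}{Taylor expansion.} As $L$ is finite separable over $k(g)$, there is a unique $k$-algebra homomorphism
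\[
\Phi\colon L\to L[[z_1,\dots,z_N]],\qquad\Phi(u)=\sum_\beta\Phi_\beta(u)z^\beta,
\]
with $\Phi_0=\mathrm{id}$ and $\Phi(g_i)=g_i(1+z_i)$. Let $\beta\neq0$, and let $q$ be the least power of $p$ greater than all the $\beta_i$, so that $q\leq p|\beta|$. Applying $\Phi$ to \eqref{eq:expansion} and reducing modulo $(z_1^q,\dots,z_N^q)$ gives
\[
\Phi_\beta(u)=\sum_\alpha\binom{\alpha}{\beta}g^\alpha u_{\alpha,q}^{\,q}.
\]
If $u\in U$, then \eqref{eq:w0} applies to the $g_i$ and the $u_{\alpha,q}$. Together with \eqref{eq:orth} it yields
\[
w_0(\Phi_\beta(u))\geq v(u)-N(q-1)\delta-(N+1)q\delta\geq v(u)-(2N+1)p\delta|\beta| .
\]
Fix a rational number $\rho$ with $(2N+1)p\delta<\rho<(2N+2)p\delta$. Let $\sA$ be the ring of series $\sum c_\beta z^\beta\in L[[z]]$ with $w_0(c_\beta)+\rho|\beta|\to\infty$. It carries the Gauss valuation
\[
\widetilde w\Big(\sum c_\beta z^\beta\Big)=\min_\beta\big(w_0(c_\beta)+\rho|\beta|\big),
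\]
which is discrete and extends to $\Frac\sA$. We have shown that
\begin{equation}\label{eq:taylor}
\Phi(u)\in\sA\quad\text{and}\quad\widetilde w(\Phi(u)-u)>v(u)\qquad(0\neq u\in U).
\end{equation}

\step{5}{The valuation $w$.} Since $U$ generates the field $L$, we have $\Phi(L)\subseteq\Frac\sA$. Put $w:=\widetilde w\circ\Phi$. By \eqref{eq:w0} and \eqref{eq:taylor},
\begin{equation}\label{eq:w}
w(u)\geq\lfloor mv(u)\rfloor/m\qquad(0\neq u\in U).
\end{equation}
This proves (\ref{it:close}). It also gives $w(c)\geq1$, so $w$ is non-trivial.

Let $t_j\in U$ be non-zero generators of $L_0$. Then $\widetilde w(t_j)=0$ and $\widetilde w(\Phi(t_j)-t_j)>0$. So every non-zero $a\in k[t_1,t_2,\dots]$ satisfies $\widetilde w(\Phi(a)-a)>0=\widetilde w(a)$. Hence $w$ is trivial on $L_0$.

The subfield $L(z)\cdot\Phi(L)$ of $\Frac\sA$ is algebraic over $L(z)$, so it has transcendence degree $N$ over $\Phi(L)$. Because $\rho$ is rational, the residue field of $\widetilde w$ on $L(z)$ has transcendence degree $2N-1$ over $k$. The transcendence degree of a residue extension is at most that of the field extension. So the residue field of $w$ has transcendence degree at least $N-1$ over $k$. By Zariski's lemma \cite[Lemma 2.45]{KM98}, $w$ is a multiple of $\ord_E$ for a prime divisor $E$ over $X$. This divisor dominates $T$, since $w$ is trivial on $L_0$.

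\step{6}{The bound on $\lambda(w)$.} We have $\Phi\circ\theta_i=(1+z_i)\frac{\partial}{\partial z_i}\circ\Phi$, because both sides are derivations along $\Phi$ and they agree on the $g_j$. The operator $(1+z_i)\frac{\partial}{\partial z_i}$ lowers $\widetilde w$ by at most $\rho$ on $\sA$, and by the quotient rule also on $\Frac\sA$. Therefore $w(\theta_iu)\geq w(u)-\rho$ for all $u\in L$. For any frame $y$ we have $\dlog y=\det(\theta_iy_j/y_j)\dlog g$, and so
\[
w(h_y)\leq w(h_g)+N\rho\leq v(h_g)+\delta+N\rho\leq\lambda(v)+\eps .
\]
The middle inequality is \eqref{eq:w} for $u=1/h_g$. This proves (\ref{it:disc}).
\end{proof}

\subsection{Construction of the model}

\begin{proposition}\label{prop:cover}
Let $D_0$ be a $\bQ$-Cartier $\bQ$-divisor on $Z$ such that
\[
\ord_E(D_0)\leq\ord_E\xi+1\qquad\text{for every prime divisor $E$ over $Z$.}
\]
Let $G$ be an effective Cartier divisor on $Z$ whose support contains the non-regular locus of $Z$ and the supports of $D_0$ and $K_Z$. Then for every rational $\gamma>0$ there are a model $\mu\colon Y\to Z$, a Cartier divisor $M$ on $Y$, and finitely many functions $h_1,\dots,h_s$ of the form $h_g$, such that
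\[
\sO_Y(M)=\sum_{i=1}^s h_i^{-1}\sO_Y\qquad\text{and}\qquad M\geq\mu^*(D_0-\gamma G).
\]
\end{proposition}

\begin{proof}
Choose $r>0$ with $rD_0$ Cartier and $r\gamma$ an integer. Let $V$ be a valuation ring of $L$ containing $L_0$, of any rank. Choose an affine neighborhood $\Spec R\subseteq Z$ of its center on which $rD_0=\divi y_0$ and $G=\divi c$, and put $y=y_0/c^{r\gamma}$. We claim that
\begin{equation}\label{eq:local}
h_g^r/y\in V\qquad\text{for some frame }g .
\end{equation}

The valuation ring $V[1/c]$ has its center $x$ outside $G$. So $X$ is smooth at $x$, the form $\xi$ generates $\omega_X$ at $x$, and $y$ is a unit at $x$. Choose $g_i\in\sO_{X,x}$ whose differentials form a basis of $\Omega_{X,x}$. If $x$ is not the generic point, we can take $g_1\in\fm_x$, since $k$ is perfect. Then $h_g^r/y$ is a unit of $\sO_{X,x}$ times $(g_1\cdots g_N)^r$. This proves \eqref{eq:local} if $V[1/c]=V$. It also proves it if $V[1/c]\neq L$, because then $h_g^r/y$ lies in the maximal ideal of $V[1/c]$, which is contained in $V$.

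In the remaining case $V\neq V[1/c]=L$. Then $\fq=\sqrt{cV}$ is a prime of height one, so $V_\fq$ is the ring of a real valuation $v$ with $v(c)>0$. We show that $\lambda(v)\geq v(y_0)/r$. We may assume $\lambda(v)<\infty$. Apply Proposition~\ref{prop:approx}, with $S$ consisting of $y_0$ and generators of the $L_0$-algebra $R$. The resulting valuation $w$ is centered on $\Spec R$. By the hypothesis on $D_0$ and \eqref{eq:divisorial},
\[
\frac{v(y_0)-\eps}{r}\leq\frac{w(y_0)}{r}\leq\lambda(w)\leq\lambda(v)+\eps .
\]
Letting $\eps\to0$ gives $\lambda(v)\geq v(y_0)/r>v(y)/r$. So some frame $g$ has $h_g^r/y\in\fq V_\fq\subseteq V$. This proves \eqref{eq:local}.

For a fixed chart and frame, the valuation rings that contain $R$ and $h_g^r/y$ form an open subset of the Zariski--Riemann space of $L/L_0$. That space is quasi-compact \cite[Chapter VI, \S17]{ZS60}. Hence finitely many functions $h_1,\dots,h_s$ suffice for all $V$. In particular, $\max_i\ord_Eh_i\geq\ord_E(D_0-\gamma G)$ for all prime divisors $E$ over $Z$. Let $Y$ be the normalized blow-up of the fractional ideal $\sum h_i^{-1}\sO_Z$, and define $M$ by the formula in the statement. The coefficient of $M$ along a prime divisor $E\subset Y$ is $\max_i\ord_Eh_i$, which finishes the proof.
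\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Lemmas}

The first lemma is the theorem of Miyaoka--Mori \cite{MM86} and Boucksom--Demailly--P\u aun--Peternell \cite{BDPP13}, adapted to normal varieties with arbitrary singularities.

\begin{lemma}\label{lem:uniruled}
Let $F$ be a normal projective variety over an algebraically closed field of characteristic $p$. If $F$ is not uniruled, then $K_F$ is pseudo-effective.
\end{lemma}

\begin{proof}
We may assume that the ground field is uncountable. Put $n=\dim F$. Choose an exact sequence $0\to\sK\to\sE_0\to\Omega_F\to0$ with $\sE_0$ locally free. Let $\mu\colon Y\to F$ be a model, isomorphic over the smooth locus, on which $\sE_1:=\mu^*\sK/\text{torsion}$ is locally free. Then
\[
0\to\sE_1\to\mu^*\sE_0\to\mu^*\Omega_F\to0
\]
is exact, and the Cartier divisor class $P=c_1(\mu^*\sE_0)-c_1(\sE_1)$ pushes forward to $K_F$.

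Suppose that $K_F$ is not pseudo-effective. Then neither is $P$. The pseudo-effective cone is dual to the cone of movable curves in every characteristic \cite{BDPP13}, \cite[Theorem 2.22]{FL17}. So through a very general point $y\in Y$ there is a curve of negative $P$-degree. Let $C\to Y$ be its normalization, and let $\iota\colon C\to F$ be the composition with $\mu$.

The curve $\iota(C)$ meets the smooth locus of $F$. Hence the sequence above remains exact on $C$, and \cite[Theorem I.2.16]{Kol96} and Riemann--Roch give
\begin{align*}
\dim_{[\iota]}\Hom(C,F)&\geq\dim\Hom(\iota^*\Omega_F,\sO_C)-\dim\Ext^1(\iota^*\Omega_F,\sO_C)\\
&=-P\cdot C+n\,\chi(\sO_C).
\end{align*}
Precomposing with Frobenius morphisms keeps the genus and makes this bound larger than $n$. Then $\iota$ deforms while the image of a point over $y$ stays fixed. Bend-and-break \cite[Proposition 3.1]{Deb01} gives a rational curve through $\mu(y)$. Thus $F$ is uniruled.
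\end{proof}

\begin{lemma}\label{lem:descent}
In the setting of Theorem~\ref{thm:main}, if $(F,\Delta_F)$ is birationally pseudo-effective, then so is $(Z,\Delta|_Z)$.
\end{lemma}

\begin{proof}
Let $Z'$ be a model of $Z$, and put $B'=(\Delta|_Z)^{\log}_{Z'}$. Let $\nu\colon F'\to Z'$ be the normalization of the component of $Z'_{\oeta}$ that lies over the chosen component of $X_{\oeta}$. Then $F'$ is a model of $F$. By duality, $\nu^*K_{Z'}\sim K_{F'}+C'$, where $C'\geq0$ is the conductor. We claim that
\[
C'+\nu^*B'\geq(\Delta_F)^{\log}_{F'}.
\]
Let $E'\subset F'$ be a prime divisor, lying over the prime divisor $E\subset Z'$. If $E$ has coefficient $1$ in $B'$, then the left side has coefficient at least $1$ along $E'$. Otherwise $Z'\to Z$ is an isomorphism at the generic point of $E$, and $B'=\Delta$ there. In that case $E'$ is not exceptional over $F$, and the left side has the same coefficient along $E'$ as $\Delta_F$. This proves the claim. So $\nu^*(K_{Z'}+B')$ is pseudo-effective, and hence so is $K_{Z'}+B'$.
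\end{proof}

The last lemma is a version, uniform in the model, of a standard non-vanishing statement; compare \cite[Chapter V]{Nak04} and \cite{CHMS14}.

\begin{lemma}\label{lem:uniform}
Let $(Z,B)$ be birationally pseudo-effective, and let $A$ be an effective very ample divisor on $X$. If $m>0$ and $mB$ is integral, then there is $\sigma\in L^\times$ that lies in
\[
W(Z'):=H^0\big(Z',\,m(K_{Z'}+B^{\log}_{Z'})+(N+1)A\big)
\]
for all models $Z'$ of $Z$. Here $A$ also denotes its pullback to $Z'$.
\end{lemma}

\begin{proof}
The $W(Z')$ form a decreasing directed family of subspaces of the finite-dimensional $L_0$-space $W(Z)$. So it suffices to show that each of them is non-zero.

The divisor $P=(m-1)(K_{Z'}+B^{\log}_{Z'})+B^{\log}_{Z'}$ is integral and pseudo-effective. Hence $P+A$ is $\bQ$-linearly equivalent to the sum of an ample and an effective divisor. Therefore, for $q\gg0$, there is a non-zero $u\in H^0(Z',K_{Z'}+q(P+A))$. Choose a frame $g$ with $g_i\in H^0(X,A)$. The elements $g^\alpha u$ with $0\leq\alpha_i<q$ form a basis of $L$ over $L^q$, so $\phi_q(g^\alpha u)\neq0$ for some $\alpha$. Since $g^\alpha u\in H^0(Z',K_{Z'}+q(P+(N+1)A))$, the element $\phi_q(g^\alpha u)$ lies in $W(Z')$ by \eqref{eq:trace}.
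\end{proof}

\subsection{The proof}

We begin with an absolute statement, in which $f$ need not be separable. The identity map of $\bP^d$ shows that its coefficient $d+1$ is optimal.

\begin{theorem}\label{thm:absolute}
Let $\Delta$ be an effective $\bQ$-divisor on $X$ such that $(Z,\Delta|_Z)$ is birationally pseudo-effective. If $H$ is a very ample divisor on $T$, then $K_X+\Delta+(d+1)f^*H$ is pseudo-effective.
\end{theorem}

\begin{proof}
We may assume that $H$ is effective and that the coefficients of $\Delta$ are at most $1$. Fix an effective very ample divisor $A$ on $X$ and a rational number $\eps>0$. We omit pullbacks of $A$ and $H$ from the notation. Put
\[
\Lambda:=K_X+\Delta+\eps A .
\]
It suffices to show that some multiple of $\Lambda+(d+1)H$ has a non-zero section.

\step{1}{An ample divisor on a model of the generic fiber.} Choose $m_0>(N+1)/\eps$ with $m_0\Delta$ integral, and let $\sigma_0$ be given by Lemma~\ref{lem:uniform} for $m_0$. On $Z$ put
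\[
D_0:=-\frac1{m_0}\big(\divi\sigma_0+(N+1)A\big).
\]
On every model $Z'$, the pullback of $D_0$ is at most $K_{Z'}+(\Delta|_Z)^{\log}_{Z'}$. So $D_0\leq(K_X+\Delta)|_Z$, and $D_0$ satisfies the hypothesis of Proposition~\ref{prop:cover}. Moreover $D_0+\eps A$ is ample.

Take $G$ as in that proposition, and $\gamma>0$ so small that $D_0-\gamma G+\eps A$ is still ample. We obtain $\mu\colon Y\to Z$, $M$ and $h_1,\dots,h_s$. As $\mu$ is the blow-up of an ideal, there is an effective Cartier divisor on $Y$ whose negative is $\mu$-ample. Subtracting a small rational multiple of it from $\mu^*(D_0-\gamma G+\eps A)$ gives an \emph{ample} $\bQ$-Cartier $\bQ$-divisor $D$ on $Y$ with
\begin{equation}\label{eq:D}
D\leq M+\eps A\qquad\text{and}\qquad\mu_*D\leq\Lambda|_Z .
\end{equation}

\step{2}{The minimal twist.} Choose $r>0$ such that $rD$ is Cartier and $r\eps$ and $r\Delta$ are integral. Write $R_j=H^0(Y,jD)$. Fix a sufficiently large multiple $m$ of $r$ such that $R_m\neq0$ and
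\begin{enumerate}[(a)]
\item $R_m=\sum_ih_i^{-1}H^0(Y,mD-M)$;
\item $H^0(Y,r(m-1)D+r\eps A)=R_{r(m-1)}\cdot H^0(X,r\eps A)$;
\item $R_{jm}=(R_m)^j$ for all $j\geq1$.
\end{enumerate}
Properties (a) and (b) follow from Serre vanishing, applied to the kernels of the surjections $\sO_Y(-M)^{\oplus s}\to\sO_Y$ and $H^0(X,r\eps A)\otimes_k\sO_Y\to\sO_Y(r\eps A)$. Property (c) holds since $D$ is ample.

For a $\bQ$-divisor $P$ on $X$ put $V(P):=L_0\cdot H^0(X,P)$. Then $V(P)\cdot V(P')\subseteq V(P+P')$, and $H^0(Z,P|_Z)$ is the increasing union of the spaces $V(P+\ell H)$. By \eqref{eq:D}, $R_m\subseteq H^0(Z,m\Lambda|_Z)$. So there is a least integer $\ell\geq0$ with
\begin{equation}\label{eq:ell}
R_m\subseteq V(m\Lambda+\ell H).
\end{equation}
We will show that \eqref{eq:ell} also holds with $\ell$ replaced by
\[
\ell':=\Big\lfloor\frac{m-1}{m}\,\ell\Big\rfloor+d+1 .
\]
Then $\ell\leq\ell'$, that is, $\ell\leq m(d+1)$. As $R_m\neq0$, this gives $H^0(X,m(\Lambda+(d+1)H))\neq0$, as required.

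By (a), it is enough to show that $\sigma\in V(m\Lambda+\ell'H)$ when $\sigma=\tau/h_i$ with $\tau\in H^0(Y,mD-M)$. We fix such $\sigma$ and $\tau$.

\step{3}{Powers of $\tau$.} Put
\[
\Gamma:=(m-1)\Lambda+\eps A=m\Lambda-K_X-\Delta .
\]
By \eqref{eq:D}, $\tau\in H^0(Y,(m-1)D+\eps A)\subseteq H^0(Z,\Gamma|_Z)$. Apply (b) to $\tau^r$, raise to the power $m/r$, and use (c) and \eqref{eq:ell}. This gives
\[
\tau^m\in(R_m)^{m-1}\cdot H^0(X,m\eps A)\subseteq V\big(m\Gamma+(m-1)\ell H\big).
\]
Choose $\ell_0$ such that $\tau^b\sigma\in V(b\Gamma+m\Lambda+\ell_0H)$ for all $0\leq b<m$. Writing $q-1=jm+b$ with $0\leq b<m$, we obtain for every $q$ that
\begin{equation}\label{eq:power}
\tau^{q-1}\sigma\in V\Big((q-1)\Gamma+m\Lambda+\big(j(m-1)\ell+\ell_0\big)H\Big).
\end{equation}

\step{4}{Applying the Cartier operator.} Choose a separating transcendence basis $t_1,\dots,t_d$ of $L_0/k$ in $H^0(T,H)$. The monomials $t^\alpha$ with $0\leq\alpha_i<q$ span $L_0$ over $L_0^q$, and they lie in $H^0(T,d(q-1)H)$. Since $\ell'>\frac{m-1}{m}\ell+d$, for $q\gg0$ we have
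\[
j(m-1)\ell+\ell_0+d(q-1)\leq q\ell' .
\]
Since $\Delta\geq0$, we also have $(q-1)\Gamma+m\Lambda\leq K_X+q(m\Lambda-K_X)$. So \eqref{eq:power} implies
\[
\tau^{q-1}\sigma\in L_0^q\cdot H^0\big(X,\,K_X+q(m\Lambda+\ell'H-K_X)\big).
\]
The divisor $m\Lambda+\ell'H-K_X$ is integral. Hence \eqref{eq:fixed} and \eqref{eq:trace} give
\[
\sigma=\tau\,\phi_q(1/h_i)=\phi_q(\tau^q/h_i)=\phi_q(\tau^{q-1}\sigma)\in V(m\Lambda+\ell'H).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (\ref{it:lc}), every model $\mu\colon F'\to F$ satisfies
\[
K_{F'}+(\Delta_F)^{\log}_{F'}\geq\mu^*(K_F+\Delta_F).
\]
In case (\ref{it:nur}), every $K_{F'}$ is pseudo-effective by Lemma~\ref{lem:uniruled}. So it suffices to treat case (\ref{it:bir}).

The morphism $T^e\to T$ is finite and flat, and $f$ is separable. Hence $X\times_TT^e$ is integral, and its normalization is $X^e$. Let $\pi\colon X^e\to X$ be the induced finite morphism. Over the smooth locus of $X$, the fiber product is Gorenstein, and its relative dualizing sheaf over $T^e$ is the pullback of $\omega_{X/T}$. Let $\Delta^e\geq0$ be the sum of $\pi^*\Delta$ and the conductor. Then
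\[
K_{X^e/T^e}+\Delta^e\sim_\bQ\pi^*(K_{X/T}+\Delta).
\]

The geometric generic fiber of $f^e$ is finite and birational over that of $f$. The conductor divisors add up along this factorization, by the transitivity of duality for finite morphisms. So the pair attached to $(X^e,\Delta^e)\to T^e$ is again $(F,\Delta_F)$. By Lemma~\ref{lem:descent}, Theorem~\ref{thm:absolute} applies to $f^e$.

Let $H$ be very ample on $T$, and let $H^e$ be its copy on $T^e$. The pullback of $K_T+(d+1)H$ to $T^e$ is linearly equivalent to $q(K_{T^e}+(d+1)H^e)$. Therefore
\[
\pi^*\Big(K_{X/T}+\Delta+\frac1q f^*\big(K_T+(d+1)H\big)\Big)\sim_\bQ K_{X^e}+\Delta^e+(d+1)(f^e)^*H^e
\]
is pseudo-effective. We conclude by descending along $\pi$ and letting $q\to\infty$.
\end{proof}

\section{Inseparable morphisms}\label{sec:insep}

\subsection{Proof of Theorem~\ref{thm:insep} and Corollary~\ref{cor:iff}}

A suitable blow-up of a general point of $T$ makes the fiber product non-normal along a divisor. We do this at so many points that the conductor outweighs $K_{X/T}$.

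\begin{proof}[Proof of Theorem~\ref{thm:insep}]
Put $n=N-d$. As $f$ is inseparable, $\Omega_{X/T}$ has generic rank greater than $n$. By semicontinuity, $f^*\Omega_T\to\Omega_X$ has rank less than $d$ at every smooth point of $X$. Let $T^0\subseteq T$ be a dense open set over which $f$ is flat and every component of every fiber meets the smooth locus of $X$.

\step{1}{The blow-ups.} Define $b\colon\bP'\to\bP^d$ as follows. Blow up $o=(1:0:\dots:0)$, then a point of the exceptional divisor, and then a point where the two exceptional divisors meet. This uses $d\geq2$. The last exceptional divisor $E$ satisfies $\ord_E\fm_o=2$. Hence $b^*\Omega_{\bP^d}\to\Omega_{\bP'}$ is zero along $E$. Fix an ample divisor $P_0$ on $\bP'$ and $c>0$ such that $b^*\sO(c)\otimes\sO(-P_0)$ has a non-zero section.

Let $H$ be very ample on $T$, and let $m>0$. By Bertini's theorem, $d+1$ general sections of $mH$ define a finite morphism $\psi\colon T\to\bP^d$ that is \'etale over $o$, with $\Sigma:=\psi^{-1}(o)\subset T^0$. The set $\Sigma$ has $m^dH^d$ points. Put $T':=T\times_{\bP^d}\bP'$. It is obtained from $T$ by three point blow-ups over each $t\in\Sigma$, and it contains a copy $E_t$ of $E$ over each such $t$. The pullback $P$ of $P_0$ to $T'$ is ample, and the pullback of $cmH$ minus $P$ is linearly equivalent to an effective divisor.

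\step{2}{The conductor.} The scheme $W=X\times_TT'$ is integral, because $f$ is flat over $T^0$. Let $X'$ be its normalization, with morphisms $\pi\colon X'\to X$ and $f'\colon X'\to T'$. Pseudo-effectivity is preserved by birational pushforward, so it suffices to prove the theorem for this $X'$.

The generic point of every prime divisor of $X'$ maps into the smooth locus of $X$. So Weil divisors can be pulled back by $\pi$, and effective ones stay effective. Over the smooth locus of $X$, flat base-change shows that $W$ is Gorenstein and that $\omega_{W/T'}$ is the pullback of $\omega_{X/T}$. Hence
\[
K_{X'/T'}+C\sim\pi^*K_{X/T},
\]
where $C\geq0$ is the conductor.

Let $t\in\Sigma$, and let $x$ be a generic point of $X_t\times E_t\subset W$. The fiber of $\Omega_W$ at $x$ is the cokernel of the map $\Omega_T\to\Omega_X\oplus\Omega_{T'}$ at $x$. The first component of this map has rank less than $d$, and the second is zero. So the cokernel has dimension greater than $N$. Thus $W$ is singular at the codimension one point $x$, and therefore not normal there. It follows that $C$ contains a prime divisor $C_t$ that is finite over a component of $X_t\times E_t$.

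\step{3}{Intersection numbers.} Fix an ample Cartier divisor $A$ on $X$, independent of $m$, such that $A-K_{X/T}$ is linearly equivalent to an effective divisor. Suppose that $K_{X'/T'}$ is pseudo-effective. Then so is $\pi^*A-C$. Intersect it with $\zeta:=(\pi^*A)^n\cdot(f'^*P)^{d-1}$, which is a product of nef classes. We have $C_t\cdot\zeta\geq1$ for each $t$, since $A$ is ample on $X_t$ and $P$ is ample on $E_t$. Therefore
\[
m^dH^d\leq C\cdot\zeta\leq\pi^*A\cdot\zeta\leq(cm)^{d-1}\,A^{n+1}\cdot(f^*H)^{d-1}.
\]
As $c$, $A$ and $H$ do not depend on $m$, this fails for $m\gg0$.
\end{proof}

\begin{example}\label{ex:threefold}
Let $S$ be an abelian surface, and let $u_0,u_1,u_2$ be general sections of a very ample line bundle $\sL$ on $S$. Imitating wild conic bundles, put
\[
X=\{s_0u_0^p+s_1u_1^p+s_2u_2^p=0\}\subset\bP^2\times S,
\]
and let $f\colon X\to\bP^2$ be the projection. The threefold $X$ is a $\bP^1$-bundle over $S$, so it is smooth. The fibers of $f$ are members of $|\sL^p|$, and $H^1(S,\sL^{-p})=0$. Hence $f_*\sO_X=\sO_{\bP^2}$. The geometric generic fiber is $p$ times the generic member of the net spanned by the $u_i$. That member is a smooth connected curve of genus at least $2$.

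Take $T'\to\bP^2$ as in Theorem~\ref{thm:insep}. By \cite{CP}, the threefold $X\times_{\bP^2}T'$ has a projective resolution $X'$ that is an isomorphism over its smooth locus. Then $X'\to T'$ is a fibration of smooth projective varieties with the same generic fiber as $f$, and $K_{X'/T'}$ is not pseudo-effective. So the integrality hypothesis of \cite[Theorem 1.1]{Pat25} cannot be removed. The dimensions are minimal, since a fibration over a curve is separable \cite[Lemma 7.2]{Bad01}, and a fibration of relative dimension zero is birational.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Assume (\ref{it:fiber}), and let $X'\to T'$ be as in (\ref{it:all}). This morphism is separable. Every model of its normalized geometric generic fiber is dominated by a model of the normalization of $X_{\oeta}$, and so it has pseudo-effective canonical divisor. Hence Theorem~\ref{thm:main}(\ref{it:bir}) applies with $\Delta=0$.

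Assume (\ref{it:all}). Then $f$ is separable, by Theorem~\ref{thm:insep} if $d\geq2$ and by \cite[Lemma 7.2]{Bad01} if $d=1$. Let $F'$ be a model of the normalization of $X_{\oeta}$. It is defined over a finite extension of $L_0$, together with its morphism to $X_{\oeta}$. By \cite{dJ96}, we may enlarge this extension to the function field of a smooth projective alteration $T'\to T$. Embed $F'$ in a projective space over $k(T')$, take its closure over $T'$, and normalize. We obtain $X'\to T'$ as in (\ref{it:all}), with geometric generic fiber $F'$. Restricting $K_{X'/T'}$ shows that $K_{F'}$ is pseudo-effective.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:neftangent}}

We compare successive Frobenius base-changes by means of foliations, as is done in \cite{PW22,EP23}.

\begin{proof}[Proof of Theorem~\ref{thm:neftangent}]
The morphism $\pi\colon X^1\to X$ is purely inseparable of height at most one. Let $\sG\subseteq\sT_{X^1}$ be the sheaf of derivations that vanish on $\sO_X$. The canonical bundle formula for such morphisms (see \cite{Eke87} and \cite[Section 2]{PW22}) reads
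\[
K_{X^1}\sim\pi^*K_X+(p-1)c_1(\sG).
\]
For $T^1\to T$ the same formula holds with $\sG$ replaced by $\sT_{T^1}$. A derivation that vanishes on $L$ and on $L_0^{1/p}$ is zero on $k(X^1)$. So $\sG\to(f^1)^*\sT_{T^1}$ is injective. If $\sQ$ is its cokernel, then subtracting the two formulas gives
\[
\pi^*K_{X/T}\sim K_{X^1/T^1}+(p-1)c_1(\sQ).
\]

The divisor $c_1(\sQ)$ is pseudo-effective. Indeed, the torsion of $\sQ$ contributes an effective divisor. On a suitable model of $X^1$, the pullback of $\sQ$ modulo torsion is a locally free quotient of a nef bundle, so its determinant is nef.

Thus $K_{X/T}$ is pseudo-effective if $K_{X^1/T^1}$ is. By iteration, it is enough to treat $K_{X^e/T^e}$ for one value of $e$. For $e\gg0$ the morphism $f^e$ is separable, and $F$ is the normalization of a component of its geometric generic fiber. Birational pseudo-effectivity is preserved by increasing the boundary. Hence Theorem~\ref{thm:main} applies to $f^e$.
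\end{proof}

\end{document}
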